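\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{oss}{{\bf Remark}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\J}{\mathcal J}
\newcommand{\ii}{\mathrm i}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Hydrodynamic Limit beyond Shocks without Artificial Viscosity\\
for an Anharmonic Rod under Boundary Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a rod of $N\times M^{d-1}$ oscillators, $d\ge3$, made of parallel
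anharmonic chains which are fixed at one end and pulled at the other. A heat
bath exchanges momentum and stretch between nearest neighbours. Its strength
is an arbitrary positive constant, independent of $N$. For
$N^{1/(2d)}\ll M\ll N^{1/2}$ and initial data of any size, we prove that under
hyperbolic scaling the profiles of stretch and momentum are strongly compact,
and that their limit points are global weak solutions of the isothermal Euler
equations with boundary conditions. Earlier derivations in the shock regime
require a noise of strength $\gg\sqrt N$. The proof applies compensated
compactness to the conditional means of the configuration given adaptively
chosen noisy observations. We also obtain local and global forms of the second
law, and show that sound waves on a ring are damped on the hyperbolic time
scale.
\end{abstract}

\section{Introduction}

A hydrodynamic limit derives a conservation law from a particle dynamics by
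rescaling space and time. In principle nothing else should change along the
limit: the microscopic rules are given once and for all, and only the sample
grows.

Under hyperbolic scaling there are two general methods that achieve this.
Coupling gives the entropy solution, shocks included, for attractive systems
with one conserved quantity \cite{Rez}. Relative entropy covers several
conserved quantities as long as the solution is smooth \cite{Yau,OVY,BO}. For
systems with shocks, the available tool is the stochastic compensated
compactness of Fritz. It was applied to the Leroux system in \cite{FT}, and in
\cite{Fritz} to an anharmonic chain whose limit is the p-system
\begin{equation}\label{psys}
\partial_t r-\partial_x p=0,\qquad \partial_t p-\partial_x\tau(r)=0 .
\end{equation}
Marchesani and Olla \cite{MO1} treated a finite chain under tension. In
\cite{MO2} they also obtained the boundary conditions and, in expectation, the
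Clausius inequality.

In all these works on systems with shocks, the strength $\sigma$ of the noise
diverges with the size, $\sqrt N\ll\sigma\ll N$. This \emph{artificial
viscosity} spreads a shock over so many sites that local equilibrium holds even
inside it. When $\sigma$ is fixed, the two-block estimate of \cite{GPV} reaches
only distances $o(\sqrt N)$ and does not exclude oscillations on longer scales.

This article removes the artificial viscosity for a version of the model of
\cite{MO1} in three or more dimensions. The chains are placed side by side to
form a thin rod, and the noise acts on every bond of the lattice. Thus:
\begin{enumerate}
\item each particle interacts only with its nearest neighbours;
\item the potential, the temperature and the noise do not depend on $N$, and
the noise may be as weak as one likes;
\item the initial data need not be small or regular, and the time is arbitrary.
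\end{enumerate}
We prove that the limit points of the profiles are weak solutions of
\eqref{psys}. To our knowledge this is the first such result for a genuinely
nonlinear system, general data and a local dynamics independent of $N$.

Block averages are poorly suited to this problem, because small blocks
fluctuate too much and large ones do not resolve the shocks. We replace them by
the expectations of a fictitious observer, who takes a noisy reading of a box
average only when its conditional variance is far above the thermal value. The
observer does not affect the dynamics. We show that these expectations solve a
discrete viscous p-system whose errors are all controlled by the entropy
dissipation. The thermal fluctuations, which force $\sigma\to\infty$ in the
usual argument, have been averaged out.

Reducing correlations by conditioning is the idea of the pinning lemma
\cite{Mon,RT} and of stochastic localisation \cite{Eldan}. Here it is used
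dynamically, and its cost is paid by the dissipation. The multiscale estimate
of Section \ref{sub:static} uses Stein's kernel \cite{Stein}. It depends on
$d\ge3$ for the same reason as the estimates of \cite{EMY,LY} for the exclusion
process. The deterministic compactness theorem that we need is essentially that
of Shearer \cite{Shearer}, following Tartar, Murat and DiPerna
\cite{Tartar,Murat,DiPerna}. We include a short proof.

We then turn to thermodynamics. The Clausius inequality is shown to hold almost
surely, together with a local version of it. On a ring, macroscopic motion is
shown to die out on the hyperbolic time scale.

Three questions are left open. We do not treat the single chain, or $d=2$, at
fixed $\sigma$. As in \cite{Fritz,MO1,MO2}, we do not prove that the limit point
is unique. Finally, the convergence is strong in $L^\alpha$ only for
$\alpha<2$, so concentration of energy is not excluded.

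\section{The Model and the Main Theorem}

Fix $d\ge3$, $\sigma>0$, $T>0$ and a tension $\bar\tau\in C^1([0,T])$. The rod
is $\Lambda=\{1,\dots,N\}\times\{1,\dots,M\}^{d-1}$, where $M=M(N)$ satisfies
\begin{equation}\label{width}
\lim_{N\to\infty}\frac N{M^{2d}}=\lim_{N\to\infty}\frac{M^2}{N}=0 .
\end{equation}
Let $e$ be the first unit vector. The sections of the rod are
$S_n=\{n\}\times\{1,\dots,M\}^{d-1}$, each with $|S|=M^{d-1}$ sites. We write
$\nabla$ for the discrete gradient along the nearest neighbour bonds of
$\Lambda$, $\Delta=-\nabla^*\nabla$ for the Laplacian, $\|\cdot\|$ for the
Euclidean norm, and $\bar a_B$ for the average of a field $a$ over a set $B$.

The potential $V$ is smooth, with $\int e^{-V}dr=1$, and
\begin{equation}\label{V}
0<c_1\le V''\le c_2,\qquad V''\text{ is nondecreasing and not constant.}
\end{equation}
This includes the potentials of \cite{MO1}. Each site $i$ carries a stretch and
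a momentum, $\xi_i=(r_i,p_i)$, and we set $\zeta_i=(V'(r_i),p_i)$. In
macroscopic time the dynamics is
\begin{equation}\label{SDE}
\begin{gathered}
d\xi=N(\mathcal A\zeta+\sigma\Delta\zeta)\,dt+\sqrt{2N\sigma}\,\nabla^*dw,\\
(\mathcal A\zeta)_i=\big(p_i-p_{i-e},\,V'(r_{i+e})-V'(r_i)\big).
\end{gathered}
\end{equation}
Here $p_{i-e}:=0$ for $i\in S_1$ and $V'(r_{i+e}):=\bar\tau(t)$ for $i\in S_N$,
and $w$ consists of independent planar Brownian motions, one for each bond. For
$M=1$ these are the equations of \cite{MO1}. The temperature is set to $1$; any
other value reduces to this one by rescaling $\xi$ and $V$.

The Gibbs function, the free energy and the equilibrium tension are
\[
G(s)=\log\int e^{sr-V(r)}dr,\qquad F(r)=\sup_s\{sr-G(s)\},\qquad \tau=F' .
\]
By Appendix \ref{app}, $c_1\le\tau'\le c_2$ and $\tau''>0$. The total free
energy density and its flux are
\[
\eta_*(r,p)=F(r)+\tfrac12p^2,\qquad q_*(r,p)=-p\,\tau(r).
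\]
Let $\lambda$ be the product measure with one-site density
$e^{-V(r)-p^2/2}/\sqrt{2\pi}$, and let $H$ be the entropy relative to
$\lambda$. We assume that the law $\mu_0$ of $\xi(0)$ satisfies
\begin{equation}\label{H0}
H(\mu_0)\le C_0|\Lambda| .
\end{equation}
Put $u^n=\bar\xi_{S_n}$ and $\zeta^n=\bar\zeta_{S_n}$. The empirical process is
\[
u_N(t,x)=u^{\lceil Nx\rceil}(t),\qquad (t,x)\in Q_T=(0,T)\times(0,1).
\]
No average is taken along the rod. We assume that there is
$u_0=(r_0,p_0)\in L^2(0,1)^2$ such that, for every smooth $\phi$,
\begin{equation}\label{init}
\int_0^1\phi\,u_N(0,x)\,dx\to\int_0^1\phi\,u_0\,dx\quad\text{in probability.}
\end{equation}

We use the formulation of the boundary conditions $p(t,0)=0$ and
$\tau(r(t,1))=\bar\tau(t)$ given in \cite{MO2}.

\begin{defn}
A pair $u=(r,p)\in L^2(Q_T)^2$ is a \emph{weak solution} if
\begin{gather}
\int_{Q_T}(r\,\partial_t\varphi-p\,\partial_x\varphi)
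+\int_0^1r_0\,\varphi(0,x)\,dx=0,\label{weakr}\\
\int_{Q_T}(p\,\partial_t\psi-\tau(r)\,\partial_x\psi)
+\int_0^1p_0\,\psi(0,x)\,dx+\int_0^T\bar\tau\,\psi(t,1)\,dt=0\label{weakp}
\end{gather}
for all $\varphi,\psi\in C^2(\overline{Q_T})$ which vanish at $t=T$ and satisfy
$\varphi(t,1)=\psi(t,0)=0$.
\end{defn}

\begin{theorem}[Main theorem]\label{main}
Let $d\ge3$ and $\sigma>0$ be fixed, and assume \eqref{width}, \eqref{V},
\eqref{H0} and \eqref{init}. For every $1\le\alpha<2$, the laws of $u_N$ are
tight in the norm topology of $L^\alpha(Q_T)^2$. Every limit point
$\mathfrak Q$ is concentrated on weak solutions.
\end{theorem}

\begin{oss}
For $d=3$ the width satisfies $N^{1/6}\ll M\ll N^{1/2}$. The upper bound says
that the noise equilibrates a section faster than sound crosses the rod, which
is what makes the limit one-dimensional. The basic estimate, Theorem
\ref{apriori}, does not use it and holds for all $M\le N$.
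\end{oss}

For a profile $u=(r,p)$ let $\mathcal F(t)=\int_0^1\eta_*(u(t,x))dx$ and
$\mathcal L(t)=\int_0^1r(t,x)dx$. Let $\mathcal F_0$ and $\mathcal L_0$ be the
same quantities for $u_0$. The work of the tension is
\[
W(t)=\bar\tau(t)\mathcal L(t)-\bar\tau(0)\mathcal L_0
-\int_0^t\bar\tau'(s)\mathcal L(s)\,ds .
\]

\begin{theorem}[Second law]\label{second}
Under the assumptions of Theorem \ref{main} the following hold.
\begin{itemize}
\item[i)] For every nonnegative $\varphi\in C^1_c(Q_T)$ and every $\delta>0$,
\[
\lim_{N\to\infty}\mathbb P\Big\{\int_{Q_T}\big(\eta_*(u_N)\,\partial_t\varphi
+q_*(u_N)\,\partial_x\varphi\big)<-\delta\Big\}=0 .
\]
\item[ii)] If the system starts in local equilibrium, in the sense that
$H(\mu_0)/|\Lambda|\to\mathcal F_0$, then $\mathfrak Q$-almost surely
$\mathcal F(t)-\mathcal F_0\le W(t)$ for almost every $t$.
\end{itemize}
\end{theorem}

\begin{oss}
If the convergence in law also holds in $L^2_{loc}$, then i) gives the Lax
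inequality $\partial_t\eta_*(u)+\partial_xq_*(u)\le0$ for the limit. This extra
condition is the analogue of Assumption A in \cite{MO1}. Part ii) does not need
it.
\end{oss}

\begin{theorem}[Damping of sound]\label{ring}
Close the rod into a ring, $\Lambda=(\mathbb Z/N\mathbb Z)\times
\{1,\dots,M\}^{d-1}$, so that $\bar\xi_\Lambda$ is conserved. Assume
\eqref{width}, \eqref{V} and \eqref{H0}. Then, for any $T_N\to\infty$,
\[
\lim_{N\to\infty}\E\Big[\frac1{T_N}\int_0^{T_N}\!\!\int_0^1
|u_N(t,x)-\bar\xi_\Lambda|\,dx\,dt\Big]=0 .
\]
\end{theorem}

\begin{oss}
For harmonic springs the longest sound wave survives for a macroscopic time of
order $N$. The damping in Theorem \ref{ring} is an effect of the nonlinearity,
and its time scale does not depend on $\sigma$.
\end{oss}

\section{The Hydrodynamic Limit}

Constants $c,C>0$ may depend on $d,\sigma,V,\bar\tau,T$ and $C_0$, but not on
$N$. We write $\mu[\,\cdot\,]$ for the expectation under a measure $\mu$. The
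variance of a vector is the sum of the variances of its components. We often
use the discrete Poincar\'e inequality: on a rectangular set $B$ with sides at
most $\ell$,
\begin{equation}\label{poinc}
\sum_{i\in B}|a_i-\bar a_B|^2\le
C\ell^2\sum_{\text{bonds }ij\subset B}|a_j-a_i|^2 .
\end{equation}

\subsection{Approximate Solutions}

Let $\mu$ be a law of finite entropy, and write
$\partial_i=(\partial_{r_i},\partial_{p_i})$. Suppose that there are
$\theta_i=(\theta_i^r,\theta_i^p)\in L^2(\mu)^2$ such that
\begin{equation}\label{ibp}
\mu[(\zeta_j-\zeta_i)\phi]=\mu[(\partial_j-\partial_i)\phi]
+\mu[(\theta_j-\theta_i)\phi]
\end{equation}
for all $i,j\in\Lambda$ and all Lipschitz $\phi\in C^1$. For a smooth positive
density $f=d\mu/d\lambda$ one takes $\theta_i=\partial_i\log f$. The Dirichlet
forms are
\[
\D_B=\sum_{\text{bonds }ij\subset B}\mu\big[|\theta_j-\theta_i|^2\big],
\qquad \D=\D_\Lambda,
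\]
and $\D=\infty$ if no such $\theta$ exists. We also associate with $\mu$ the
fields
\[
m_i=(\rho_i,v_i)=\mu[\xi_i],\qquad z_i=(s_i,v_i)=\mu[\zeta_i],\qquad
R_i=s_i-\tau(\rho_i).
\]
Taking $\phi=1$ in \eqref{ibp}, and using $\tau'\ge c_1$, we get
\begin{equation}\label{grad}
\|\nabla z\|^2\le\D,\qquad \|\nabla m\|^2\le C(\D+\|R\|^2).
\end{equation}

For $0\le k\le k_*=\lfloor\log_2M\rfloor$, cut each side of $\Lambda$ into
consecutive intervals of length $2^k$ and attach any remainder to the last one.
The products of these intervals are the \emph{boxes of level $k$}. Their sides
lie in $[2^k,2^{k+1})$. A box $B$ of level $k<k_*$ is contained in a box $B'$
of level $k+1$, its \emph{parent}, and a parent has at most $3^d$ children.

Fix $K\ge1$ and put
\[
\V_B=|B|\Var_\mu(\bar\xi_B),\qquad \U=\sum_{B:\ \V_B>K}\V_B ,
\]
where the sum runs over boxes of all levels. A box with $\V_B>K$ is called
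\emph{uncertain}. Under a Gibbs measure $\V_B$ is of order one.

We now define the observer. Give each box an independent Poisson clock of rate
$KN$, independent of the dynamics. Let $\pi_t$ be the conditional law of
$\xi(t)$ given the rings and the observations up to time $t$, so that
$\pi_0=\mu_0$. Suppose the clock of $B$ rings at time $t$.
\begin{itemize}
\item If $B$ is not uncertain for $\pi_{t-}$, nothing happens.
\item Otherwise let $X$ be the component of $\bar\xi_B$ with the larger
variance under $\pi_{t-}$, the first one in case of a tie. The observer learns
\begin{equation}\label{obs}
Y=X+(\Var_{\pi_{t-}}X)^{1/2}\,\mathcal N,
\end{equation}
where $\mathcal N$ is a new independent standard Gaussian variable.
\end{itemize}
There are finitely many rings, so this defines $\pi_t$ recursively. It follows
the Fokker--Planck equation of \eqref{SDE} between observations, and is updated
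by Bayes' rule at each of them.

From now on, when $m,z,R,\D,\U$ depend on time they refer to $\pi_t$. Between
observations
\begin{equation}\label{meq}
\dot m=N(\mathcal Az+\sigma\Delta z),
\end{equation}
and at an observation $m$ makes a jump $\delta m$ with conditional mean zero.
Set
\[
\av{X}=\frac N{|\Lambda|}\,\E\int_0^TX(\pi_t)\,dt,\qquad
\J=\frac1{|\Lambda|}\,\E\sum_{t\le T}\|\delta m(t)\|^2 .
\]
The microscopic work is $W_N(t)=\int_0^t\bar\tau\,d\bar r_\Lambda$, where
$d\bar r_\Lambda=\bar p_{S_N}dt$. The next three statements are proved in
Section \ref{sub:est}.

\begin{lem}[Energy estimate]\label{energy}
For $t\le T$ we have $\E\|\xi(t)\|^2\le C|\Lambda|$ and $\E|W_N(t)|\le C$.
\end{lem}

\begin{theorem}[Dissipation estimate]\label{apriori}
There is $K$, independent of $N$ and $M$, such that
\[
\av{\D}+\av{\U}+\av{\|R\|^2}+\J\le C\big(1+TNM^{-2d}\big).
\]
\end{theorem}

Thus the error $R_i$ in the constitutive relation has mean square $O(1/N)$, like
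the gradient of a solution of the viscous p-system with viscosity $1/N$. We fix
this value of $K$.

\begin{cor}[Block estimates]\label{block}
As $N\to\infty$,
\begin{gather}
\E\int_0^T\frac1{|\Lambda|}\sum_n\sum_{i\in S_n}|m_i-u^n|^2\,dt\to0,
\label{block1}\\
\E\int_0^T\frac1N\Big(\sum_n|\zeta^n-D\eta_*(u^n)|^2
+\sum_{n<N}|u^{n+1}-u^n|^2\Big)dt\to0,\label{block2}
\end{gather}
where $D\eta_*(r,p)=(\tau(r),p)$.
\end{cor}

\begin{prop}\label{approx}
The left hand sides of \eqref{weakr} and \eqref{weakp}, evaluated at $u_N$,
tend to zero in probability.
\end{prop}

\begin{proof}
Let $\psi_n=\psi(t,n/N)$, and write $\zeta^n=(V'_n,p^n)$. The transverse bonds
cancel when \eqref{SDE} is averaged over a section. Since $\psi_0=0$, summation
by parts gives
\begin{multline*}
d\Big(\frac1N\sum_n\psi_np^n\Big)=\Big(\frac1N\sum_n\dot\psi_np^n
-\sum_n(\psi_n-\psi_{n-1})V'_n+\psi_N\bar\tau\Big)dt\\
+\sigma\sum_n(\Delta\psi)_n\,p^n\,dt+d(\text{martingale}),
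\end{multline*}
with $\Delta$ the Laplacian of $\{1,\dots,N\}$. The martingale has variance
$O(N^{-2})$. We have $\sum_n(\Delta\psi)_n^2=O(N^{-2})$, end points included,
so the term with $\sigma$ is $O(N^{-1/2})$ in $L^2$ by Lemma \ref{energy}. Now
integrate in time, use \eqref{block2} to replace $V'_n$ by
$\tau(\bar r_{S_n})$, and use \eqref{init} at $t=0$. This gives the claim for
\eqref{weakp}. The proof for \eqref{weakr} is the same, and there the boundary
term vanishes because $\varphi(t,1)=0$.
\end{proof}

\subsection{Convergence of the Empirical Process}\label{sub:conv}

\subsubsection{Reduction of the Young Measure}

A \emph{Lax pair} is a pair $(\eta,q)$, possibly complex valued, with
$\partial_r\eta+\partial_pq=0$ and $\tau'\partial_p\eta+\partial_rq=0$. Put
\[
\Phi(r)=\int_0^r\sqrt{\tau'},\qquad \gamma=\frac{\tau''}{4\tau'},\qquad
h=\frac{\gamma}{\Phi'} .
\]
By Proposition \ref{tension}, $h$ is positive and bounded, it vanishes at
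infinity, and $\gamma,h'\in L^1(\R)$. We use oscillatory versions of the
entropies of Lax \cite{Lax}.

\begin{lem}\label{lax}
For each real $k\ne0$ there is a Lax pair $(\eta_k,q_k)$, bounded together with
its first and second derivatives, such that
\begin{equation}\label{wedge}
\eta_kq_l-q_k\eta_l=2e^{\ii(k+l)(p+\Phi(r))}(a_kb_l-b_ka_l).
\end{equation}
Here $a_k,b_k$ are functions of $r$, and $a_k\to1$, $2\ii k\,b_k\to h$ boundedly
and pointwise as $|k|\to\infty$.
\end{lem}

\begin{proof}
Since $\gamma\in L^1$, the Volterra equations
\[
a_k(r)=1+\int_{-\infty}^r\gamma\,b_k,\qquad
b_k(r)=e^{-2\ii k\Phi(r)}\int_{-\infty}^re^{2\ii k\Phi}\gamma\,a_k
\]
have a solution which is bounded uniformly in $k$. Set
\[
\eta_k=(\tau')^{-1/4}e^{\ii k(p+\Phi)}(a_k+b_k),\qquad
q_k=-(\tau')^{1/4}e^{\ii k(p+\Phi)}(a_k-b_k).
\]
From $a_k'=\gamma b_k$ and $b_k'=\gamma a_k-2\ii k\Phi'b_k$ we find the
gradients
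\[
D\eta_k=\ii k(-q_k,\eta_k),\qquad Dq_k=\ii k(-\tau'\eta_k,q_k).
\]
So this is a Lax pair with the stated bounds, and \eqref{wedge} is immediate.
An integration by parts gives
\[
2\ii k\,b_k=ha_k-e^{-2\ii k\Phi}\int_{-\infty}^r
e^{2\ii k\Phi}(h'a_k+h\gamma b_k).
\]
Hence $b_k$ and $a_k-1$ are $O(1/|k|)$ uniformly in $r$. The last integral then
tends to zero by the Riemann--Lebesgue lemma.
\end{proof}

Let $\mathscr E$ be the countable family formed by the pairs $(\eta_k,q_k)$ with
$k$ rational and by their reflections $(\eta_k(r,-p),-q_k(r,-p))$, which are
also Lax pairs. Write
\[
X_\eta(u)=\partial_t\eta(u)+\partial_xq(u).
\]

\begin{prop}\label{cc}
Let $\mathcal K$ be a bounded subset of $L^2(Q_T)^2$. Suppose that
$X_\eta(\mathcal K)$ is relatively compact in $W^{-1,3/2}(O)$ for every pair in
$\mathscr E$ and every rectangle $O\Subset Q_T$ with rational vertices. Then
$\mathcal K$ is relatively compact in $L^\alpha(Q_T)^2$ for $1\le\alpha<2$.
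\end{prop}

\begin{proof}
Any sequence in $\mathcal K$ has a subsequence which generates a Young measure
$\nu_{t,x}$, a family of probability measures on $\R^2$. The pairs are bounded,
so $X_\eta(\mathcal K)$ is bounded in $W^{-1,\infty}$. By interpolation it is
relatively compact in $H^{-1}_{loc}$. The div-curl lemma \cite{Murat,Tartar}
then says that, for almost every $(t,x)$, the measure $\nu=\nu_{t,x}$ satisfies
\[
[k,l]:=\nu[\eta_kq_l-q_k\eta_l]=\nu[\eta_k]\,\nu[q_l]-\nu[q_k]\,\nu[\eta_l]
\]
for all rational $k,l\neq0$. The right hand sides are $2\times2$ determinants,
so they obey the Pl\"ucker identity
\begin{equation}\label{plucker}
[k_1,k_2][k_3,k_4]-[k_1,k_3][k_2,k_4]+[k_1,k_4][k_2,k_3]=0 .
\end{equation}
Fix a rational $s$, take $(k_1,k_2,k_3,k_4)=(n,\,n+s,\,-n,\,-n-s)$, and let
$n\to\infty$. Put $\chi(s)=\nu[h\,e^{\ii s(p+\Phi)}]$. For any two of these
four numbers, Lemma \ref{lax} and dominated convergence give
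\[
[k,l]=\ii\Big(\frac1k-\frac1l\Big)\chi(k+l)+o(1/n).
\]
Multiplying \eqref{plucker} by $n^2$, we obtain $|\chi(s)|^2=\chi(0)^2$. By
continuity this holds for all real $s$.

Since $h>0$, it follows that $p+\Phi(r)$ is constant $\nu$-almost everywhere.
The reflected pairs give the same for $p-\Phi(r)$, so $\nu$ is a Dirac mass.
The subsequence therefore converges in measure and, being bounded in $L^2$, in
$L^\alpha$.
\end{proof}

\subsubsection{Entropy Production}

\begin{prop}\label{prod}
For every pair in $\mathscr E$ and every rectangle $O\Subset Q_T$, the laws of
$X_\eta(u_N)$ are tight in $W^{-1,3/2}(O)$.
\end{prop}

\begin{proof}
In this proof constants also depend on the pair. Let $\eta_N(t,x)$ and
$q_N(t,x)$ be the averages of $\eta(m_i)$ and $q(m_i)$ over
$S_{\lceil Nx\rceil}$. By \eqref{block1} they differ from $\eta(u_N)$ and
$q(u_N)$ by terms which tend to zero in $L^2$. It is thus enough to study
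$\partial_t\eta_N+\partial_xq_N$.

For $i\notin S_1\cup S_N$, equation \eqref{meq} reads
$\dot m_i=-N\sum_{j\sim i}J_{ij}$. Here $J_{ji}=-J_{ij}$ and
\[
J_{ij}=-(v_i,s_j)-\sigma(z_j-z_i)\ \text{ if }j=i+e,\qquad
J_{ij}=-\sigma(z_j-z_i)\ \text{ if }j-i\perp e .
\]
Let $f(r,p)=-(p,\tau(r))$, so that $Dq=D\eta\,Df$. Put $n_{ij}=(j-i)\cdot e$ and
$\epsilon_{ij}=|z_j-z_i|+|R_i|+|R_j|$. Then $J_{ij}-n_{ij}f(m_i)$ and $m_j-m_i$
are $O(\epsilon_{ij})$, and by \eqref{grad} and Theorem \ref{apriori}
\begin{equation}\label{eps}
\av{\textstyle\sum_{ij}\epsilon_{ij}^2}\le C .
\end{equation}
Define the entropy currents
\[
I_{ij}=n_{ij}\,q(m_i)+D\eta(m_i)\cdot\big(J_{ij}-n_{ij}f(m_i)\big).
\]
As $\sum_jn_{ij}=0$, we have $\frac d{dt}\eta(m_i)=-N\sum_jI_{ij}$ between
observations. These currents are antisymmetric up to second order:
\begin{align*}
I_{ij}+I_{ji}={}&n_{ij}\big\{q(m_i)-q(m_j)
-D\eta(m_j)\cdot(f(m_i)-f(m_j))\big\}\\
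&+\big(D\eta(m_i)-D\eta(m_j)\big)\cdot\big(J_{ij}-n_{ij}f(m_i)\big)
=O(\epsilon_{ij}^2).
\end{align*}
At an observation, $\eta(m_i)$ jumps by
$D\eta(m_i(t-))\cdot\delta m_i+O(|\delta m_i|^2)$.

Let $I_N(t,\cdot)$ be the piecewise linear function whose value at $n/N$ is the
average of $I_{i,i+e}$ over $S_n$. Averaging over sections, we find for
$1/N<x<1-1/N$
\begin{equation}\label{decomp}
\partial_t\eta_N+\partial_xq_N=\partial_x(q_N-I_N)+Z_N+\partial_t\mathcal M_N .
\end{equation}
The measure $Z_N$ collects the terms $O(N\epsilon_{ij}^2)$ and
$O(|\delta m_i|^2)$, and $\mathcal M_N(t,x)$ is the average over
$S_{\lceil Nx\rceil}$ of $\sum_{t'\le t}D\eta(m_i(t'-))\cdot\delta m_i(t')$.

Take $N$ so large that \eqref{decomp} holds on $O$. By \eqref{eps},
$\E\|q_N-I_N\|_{L^2(O)}^2\le C/N$, so the first term tends to zero in
$H^{-1}(O)$. The expected total variation of $Z_N$ is at most $C(1+\J)$.
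Measures embed compactly in $W^{-1,3/2}(O)$, so the second term is tight.

Finally, $\mathcal M_N$ is a martingale with values in $L^2(0,1)$ and
$\E\|\mathcal M_N(T)\|^2_{L^2}\le C\J$. Stop it at time $T$, and let
$\mathcal M^y_N(t)$ be its average over $[t,t+y]$. Orthogonality of the
increments gives
\[
\E\|\mathcal M_N-\mathcal M_N^y\|^2_{L^2(Q_T)}\le Cy,\qquad
\E\|\partial_t\mathcal M_N^y\|^2_{L^2(Q_T)}\le C/y .
\]
For every $\epsilon>0$ there is therefore a ball of $L^2(O)$ whose
$\epsilon$-neighbourhood in $H^{-1}(O)$ contains $\partial_t\mathcal M_N$ with
probability at least $1-\epsilon$. Such balls are compact in $H^{-1}(O)$, so
the third term is tight too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{cc} involves countably many conditions. By Lemma \ref{energy}
and Proposition \ref{prod}, for every $\epsilon>0$ there is a set $\mathcal K$
which satisfies all of them and contains each $u_N$ with probability at least
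$1-\epsilon$. This proves tightness. Limit points are carried by $L^2$, by
Fatou's lemma. Since $\tau$ is Lipschitz, the left hand sides of \eqref{weakr}
and \eqref{weakp} are continuous on $L^1(Q_T)^2$. We conclude by applying
Proposition \ref{approx} to a countable dense set of test functions.
\end{proof}

\subsection{Dissipation and Block Estimates}\label{sub:est}

Until the end of the proof of Theorem \ref{apriori}, $K\ge1$ is arbitrary and
constants do not depend on it.

\subsubsection{The Entropy Balance}

We use the following standard formula. Let $e^{-U}$ be a probability density on
$\R^n$, with $U$ uniformly convex and $DU$ Lipschitz, and let $a$ be a constant
positive definite matrix. Suppose that
\[
dX=(b_t-a\,DU(X))\,dt+\sqrt{2a}\,dw,
\]
where $b$ is adapted, $\E\int_0^T|b|^2dt<\infty$, and $X_0$ has finite entropy
relative to $e^{-U}$. Let $f_t$ be the relative density of $X_t$, $H_t$ its
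relative entropy, and $\theta=D\log f_t(X_t)$. Then
$\E\int_0^T|\theta|^2dt<\infty$ and
\begin{equation}\label{follmer}
H_t-H_s=\int_s^t\E[\,b\cdot\theta-\theta\cdot a\theta\,]\,dt' .
\end{equation}
See \cite{Fol,CCGL} for the integrability and \cite[Chapter 10]{AGS} for the
chain rule.

The additional drift $g$ in the next lemma is needed only in Section
\ref{sec:thermo}.

\begin{lem}\label{balance}
Let $\xi$ solve \eqref{SDE} with $dw+g\,dt$ in place of $dw$, where $g$ is
adapted and square integrable. If its law $\mu_s$ at time $s$ has finite
entropy, then
\[
H(\mu_t)+\frac{N\sigma}2\int_s^t\D(\mu_{t'})\,dt'\le H(\mu_s)
+|\Lambda|\,\E[W_N(t)-W_N(s)]+\E\int_s^t\|g\|^2dt' .
\]
\end{lem}

\begin{proof}
Add $-\epsilon\zeta\,dt+\sqrt{2\epsilon}\,dw'$ to the equation, with an
independent Brownian motion $w'$, so that \eqref{follmer} applies. The vector
field $\mathcal A\zeta$ is divergence free. Hence
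\[
N\,\E[\mathcal A\zeta\cdot\theta]=N\,\E[\mathcal A\zeta\cdot\zeta]
=|\Lambda|\,\bar\tau\,\E[\bar p_{S_N}].
\]
Moreover $\sqrt{2N\sigma}\,g\cdot\nabla\theta\le
\frac12N\sigma\|\nabla\theta\|^2+\|g\|^2$. This proves the inequality for
$\epsilon>0$. As $\epsilon\to0$ the solutions converge in $L^2$, because the
coefficients are Lipschitz. Both $H$ and $\D$ are lower semicontinuous.
\end{proof}

\begin{proof}[Proof of Lemma \ref{energy}]
The entropy inequality gives $\mu[\|\xi\|^2]\le C(H(\mu)+|\Lambda|)$. The number
$y=\sup_{t\le T}\E\|\xi(t)\|^2/|\Lambda|$ is finite for each $N$, and an
integration by parts in time gives $\E|W_N(t)|\le C\sqrt y$. By Lemma
\ref{balance} and \eqref{H0}, $y\le C(1+\sqrt y)$.
\end{proof}

\subsubsection{A Multiscale Estimate for the Tension}\label{sub:static}

In this subsection $\mu$ is any law with finite entropy and finite Dirichlet
form, and variances and covariances refer to $\mu$.

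\begin{lem}\label{var}
Let $B$ be a box of level $k$ and let $\phi$ be a $1$-Lipschitz function of
$(\xi_i)_{i\in B}$. Then
\[
\Var\phi\le C(1+4^k\D_B+\V_B).
\]
\end{lem}

\begin{proof}
Let $\lambda^u$ and $\mu^u$ be the marginals of $\lambda$ and $\mu$ on $B$,
conditioned on $\bar\xi_B=u$, and put $\hat\phi(u)=\lambda^u[\phi]$. The measure
$\lambda^u$ is uniformly log-concave on its affine subspace. By the
Bakry--\'Emery criterion \cite{BGL} it satisfies the logarithmic Sobolev and
Poincar\'e inequalities for the Euclidean gradient, and
$\lambda^u[e^{c(\phi-\hat\phi(u))^2}]\le2$. All these constants are independent
of $B$ and $u$.

The gradient of $\log(d\mu^u/d\lambda^u)$ along the subspace is the conditional
expectation of $(\theta_i-\bar\theta_B)_{i\in B}$ given the variables in $B$.
The entropy inequality, the logarithmic Sobolev inequality and \eqref{poinc}
then yield
\[
\mu\big[(\phi-\hat\phi(\bar\xi_B))^2\big]\le
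C+C\sum_{i\in B}\mu\big[|\theta_i-\bar\theta_B|^2\big]\le C(1+4^k\D_B).
\]
Writing $\xi_i=u+y_i$ with $\sum y_i=0$ and differentiating in $u$, we get
\[
D\hat\phi(u)=\lambda^u\Big[\sum_{i\in B}\partial_i\phi\Big]
-\Cov_{\lambda^u}\Big(\phi,\sum_{i\in B}\zeta_i\Big).
\]
Both terms are $O(|B|^{1/2})$, the second by the Poincar\'e inequality for
$\lambda^u$. Thus $\Var\hat\phi(\bar\xi_B)\le C\V_B$.
\end{proof}

The next estimate replaces the one-block estimate. It is essential that the
power of $K$ in front of $\D$ is smaller than one.

\begin{prop}\label{static}
We have
\[
\|R\|^2\le C\big(K^{2/d}\,\D+\U+K^2|\Lambda|M^{-2d}\big).
\]
\end{prop}

\begin{proof}
By Lemma \ref{stein} there are functions $\kappa_i=\kappa_i(r_i)$ with
\[
(V'(r_i)-s_i)\kappa_i-\kappa_i'=r_i-\tau^{-1}(s_i),\qquad
|\kappa_i|+|\kappa_i'|\le C .
\]
For a box $B$ containing $i$, define
\[
\Gamma_i(B)=\Cov\big(\overline{V'(r)}_B,\kappa_i\big)-\frac{\mu[\kappa_i']}{|B|}.
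\]
Then $\Gamma_i(\{i\})=\rho_i-\tau^{-1}(s_i)$, so
$|R_i|\le c_2|\Gamma_i(\{i\})|$. If $B'$ is the parent of $B$, applying
\eqref{ibp} to $\phi=\kappa_i-\mu[\kappa_i]$ gives
\begin{equation}\label{incr}
\Gamma_i(B)-\Gamma_i(B')=\Cov\big(\bar\theta^r_B-\bar\theta^r_{B'},\kappa_i\big).
\end{equation}
If $B$ has level $k$, then by \eqref{poinc}
\begin{equation}\label{resist}
\mu\big[|\bar\theta_B-\bar\theta_{B'}|^2\big]\le C\,2^{k(2-d)}\D_{B'} .
\end{equation}

Call a box of level $k$ \emph{good} if $\V_B\le K$ and $4^k\D_B\le K$, and put
$K_k=\min(K,2^{kd})$. For a good box and any real coefficients $a_i$,
\[
\Var\Big(\sum_{i\in B}a_i\kappa_i\Big)\le CK_k\sum_{i\in B}a_i^2 .
\]
Indeed, the bound with $K$ is Lemma \ref{var}, and the bound with $2^{kd}$ holds
because the $\kappa_i$ are bounded. By duality,
\[
\sum_{i\in B}\Cov(Y,\kappa_i)^2\le CK_k\Var Y\qquad\text{for all }Y\in L^2(\mu).
\]
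We apply this to \eqref{incr}, and also to $Y=\overline{V'(r)}_B$, whose
variance is at most $CK/|B|$ by Lemma \ref{var}. With $\omega_k=K_k2^{k(2-d)}$,
every good box of level $k$ satisfies
\begin{gather}
\sum_{i\in B}\big(\Gamma_i(B)-\Gamma_i(B')\big)^2\le C\omega_k\D_{B'}
\qquad(k<k_*),\label{good1}\\
\sum_{i\in B}\Gamma_i(B)^2\le CK_k\,K\,2^{-kd}.\label{good2}
\end{gather}
The numbers $\omega_k$ grow geometrically until $2^k\approx K^{1/d}$. Since
$d\ge3$, they decay geometrically afterwards, so that
\begin{equation}\label{sum}
\sum_k\sqrt{\omega_k}\le CK^{1/d}.
\end{equation}

If $\{i\}$ is not good, it is uncertain. Then
$\Gamma_i(\{i\})^2\le C\V_{\{i\}}$, because $\kappa_i$ and $\kappa_i'$ are
bounded and $V'$ is Lipschitz. These sites contribute at most $C\U$.

For any other site, let $B_0\subset B_1\subset\cdots$ be the boxes which contain
it. Let $k(i)$ be the largest $k\le k_*$ such that $B_0,\dots,B_k$ are all good,
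and write
\[
\Gamma_i(\{i\})=\sum_{k<k(i)}\big(\Gamma_i(B_k)-\Gamma_i(B_{k+1})\big)
+\Gamma_i(B_{k(i)}).
\]
As a function of $i$, the $k$-th increment has Euclidean norm at most
$C\sqrt{\omega_k\D}$, by \eqref{good1}. By \eqref{sum}, the sum of the
increments has squared norm at most $CK^{2/d}\D$.

It remains to add up \eqref{good2} over the good boxes $B$ at which we stop.
There are three cases.
\begin{itemize}
\item The parent is uncertain. Then $K<\V_{B'}$, and \eqref{good2} is at most
$C\V_{B'}$. The total is at most $C\U$.
\item The parent has $K<4^{k+1}\D_{B'}$. Then \eqref{good2} is at most
$C\omega_k\D_{B'}$. The total is at most $CK^{2/d}\D$.
\item The level is $k_*$. There are at most $C|\Lambda|M^{-d}$ such boxes, and
each contributes at most $CK^2M^{-d}$.\qedhere
\end{itemize}
\end{proof}

\subsubsection{The Cost of the Observations}

Observations raise the entropy of $\pi_t$, and could spoil the bound on the
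Dirichlet form. However, on average each of them adds at most one unit of
entropy, while it raises the free energy of the field $m$ by at least $cK$. We
bound the total gain of free energy and deduce that observations are rare.

\begin{proof}[Proof of Theorem \ref{apriori}]
For fixed $N$, both $\av{\U}$ and $\J$ are finite, by Lemma \ref{energy} and the
independence of the clocks.

\emph{Entropy.} The expected increase of $H(\pi_t)$ at the observation
\eqref{obs} is the mutual information of $X$ and $Y$ under $\pi_{t-}$. Signal
and noise have the same variance, so it is at most $\frac12\log2$. There are at
most $\U/K$ uncertain boxes, and each is observed at rate $KN$. The expected
number of observations is thus at most $|\Lambda|\av{\U}$. Using Lemma
\ref{balance} between consecutive rings, and then Lemma \ref{energy}, we get
\begin{equation}\label{loop1}
\av{\D}\le C(1+\av{\U}).
\end{equation}

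\emph{Jumps from below.} At an observation of $B$, the conditional mean of $X$
given $Y$ has variance at least $\Cov(X,Y)^2/\Var Y=\frac12\Var X$. Also
$\|\delta m\|^2\ge|B|\,|\delta\bar m_B|^2$ and $|B|\Var X\ge\V_B/2$. So the
conditional mean of $\|\delta m\|^2$ is at least $\V_B/4$, and
\begin{equation}\label{loop2}
K\av{\U}\le4\J .
\end{equation}

\emph{Jumps from above.} Since $D\eta_*(m_i)=z_i-(R_i,0)$, equation \eqref{meq}
gives
\[
\frac d{dt}\sum_i\eta_*(m_i)=|\Lambda|\,\bar\tau\,\bar v_{S_N}
-N\sigma\|\nabla z\|^2-\sum_iR_i\dot\rho_i .
\]
For $i\notin S_1$, the quantity $\dot\rho_i/N$ is a linear combination of
gradients of $z$ on the bonds at $i$. For $i\in S_1$ there is the additional
term $v_i$. To absorb it, let
$\Psi=\sum_{i\in S_1}v_i(\rho_i-\rho_{i+e})$. By \eqref{meq} and \eqref{grad},
\[
\frac{\dot\Psi}N\ge\frac12\sum_{i\in S_1}v_i^2-C(\D+\|R\|^2).
\]
Fix $\epsilon>0$, depending only on $c_1$, such that
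$\mathcal E(m)=\sum_i\eta_*(m_i)+\epsilon\Psi$ is uniformly convex. By Young's
inequality, between observations
\[
\dot{\mathcal E}\ge|\Lambda|\,\bar\tau\,\bar v_{S_N}-CN(\D+\|R\|^2).
\]
The jumps of $m$ are centred, so by convexity the expected sum of the jumps of
$\mathcal E$ is at least $c|\Lambda|\J$. By Lemma \ref{energy},
$\E|\mathcal E|\le C|\Lambda|$ at times $0$ and $T$, and
$\E\int_0^T\bar\tau\,\bar v_{S_N}dt=\E W_N(T)$ is bounded. Therefore
\begin{equation}\label{loop3}
\J\le C\big(1+\av{\D}+\av{\|R\|^2}\big).
\end{equation}

Combining \eqref{loop2}, \eqref{loop3}, Proposition \ref{static} and
\eqref{loop1}, we arrive at
\[
K\av{\U}\le CK^{2/d}\big(1+\av{\U}\big)+CK^2\,TNM^{-2d}.
\]
As $2/d<1$, we can fix $K$ such that $CK^{2/d}\le K/2$. This bounds $\av{\U}$.
The other three bounds follow from \eqref{loop1}, Proposition \ref{static} and
\eqref{loop3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{block}]
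Fix a level $k$ and let $\ell=2^k$. The boxes of level $k$ cut $S_n$ into pieces
$P=S_n\cap B$, and $|P|^{1/2}\bar\xi_P$ and $|P|^{1/2}\bar\zeta_P$ are
$C$-Lipschitz. Each box meets at most $2\ell$ sections. Jensen's inequality and
Lemma \ref{var} give
\[
|S|\sum_n\big(\Var_{\pi_t}u^n+\Var_{\pi_t}\zeta^n\big)
\le C\ell\big(K|\Lambda|\ell^{-d}+\ell^2\D+\U\big).
\]
Hence, by Theorem \ref{apriori},
\[
\E\int_0^T\frac1N\sum_n\big(|u^n-\bar m_{S_n}|^2+|\zeta^n-\bar z_{S_n}|^2\big)dt
\le C\Big(\ell^{1-d}+\frac{\ell^3}N\Big).
\]
This vanishes when $N\to\infty$ and then $\ell\to\infty$. By \eqref{poinc},
\eqref{grad} and Theorem \ref{apriori},
\[
\E\int_0^T\frac1{|\Lambda|}\Big(\sum_n\sum_{i\in S_n}|m_i-\bar m_{S_n}|^2
+\|\nabla m\|^2+\|R\|^2\Big)dt\le\frac{CM^2}N\to0 .
\]
Both claims follow, since $z_i=D\eta_*(m_i)+(R_i,0)$ and $D\eta_*$ is Lipschitz.
\end{proof}

\section{Thermodynamic Consequences}\label{sec:thermo}

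Entropy inequalities concern expectations. To obtain statements in probability,
we apply them to the process conditioned on an exceptional event.

Let $A_N$ be events determined by $\xi(0)$ and $w$, with
$\mathbb P(A_N)\ge\delta>0$. Denote by $\tilde\E$ the expectation given $A_N$,
and by $\nu_t$ the conditional law of $\xi(t)$. By Girsanov's theorem
\cite{Fol}, conditioning adds to $w$ an adapted drift $g$ with
$\tilde\E\int_0^T\|g\|^2dt\le2\log(1/\delta)$. The conditional measure is at
most $\mathbb P/\delta$. So Lemma \ref{energy} and \eqref{block2} remain true
for it, and $H(\nu_0)\le C|\Lambda|$, with constants that now depend on
$\delta$. Lemma \ref{balance} gives
\begin{equation}\label{tilt}
H(\nu_t)+\frac{N\sigma}2\int_0^t\D(\nu_s)\,ds\le
H(\nu_0)+|\Lambda|\,\tilde\E W_N(t)+C\le C|\Lambda| .
\end{equation}

For an interval $I$ of indices, let $\xi_I$ be the configuration on
$\bigcup_{n\in I}S_n$, and let $H_I$ be the relative entropy of its law.
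Chernoff's bound gives $\lambda\{|S|F(\bar r_{S_n})>y\}\le2e^{-y}$, and likewise
for the momentum. Thus
$\lambda[e^{(1-\epsilon)|S|\eta_*(u^n)}]\le(2/\epsilon)^2$ for $0<\epsilon<1$.
By the entropy inequality, any law $\nu$ satisfies
\begin{equation}\label{lower}
\frac{H_I(\nu)}{|\Lambda|}\ge\frac{1-\epsilon}N\sum_{n\in I}\nu[\eta_*(u^n)]
-\frac{2\log(2/\epsilon)}{|S|}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{second} ii)]
Fix a continuous $\chi\ge0$ on $[0,T]$. The functional
\[
X(u)=\int_0^T\chi(t)\big(\mathcal F(t)-\mathcal F_0-W(t)\big)dt
\]
is lower semicontinuous on $L^1(Q_T)^2$. Suppose that $\mathfrak Q(X>0)>0$. Then
for some $\delta\in(0,\frac12)$, along a subsequence, there are events $A_N$ of
probability exactly $\delta$ on which $X(u_N)>\delta$.

Let $\nu_0'$ be the initial law given the complement of $A_N$. We have
\[
\delta H(\nu_0)+(1-\delta)H(\nu_0')\le H(\mu_0)+\log2 .
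\]
By \eqref{lower}, \eqref{init} and the convexity of $\eta_*$,
$\liminf H(\nu_0')/|\Lambda|\ge\mathcal F_0$. Hence
$\limsup H(\nu_0)/|\Lambda|\le\mathcal F_0$. The work $W$ of the profile $u_N$
differs from $W_N$ by $\bar\tau(0)(\bar r_\Lambda(0)-\mathcal L_0)$, which tends
to zero in $L^1$. Now \eqref{tilt} and \eqref{lower} give
$\limsup\tilde\E X(u_N)\le0$, a contradiction. We conclude by taking a countable
dense set of functions $\chi$.
\end{proof}

The local statement requires an upper bound to match \eqref{lower}. As in
\cite{Kos}, it comes from a logarithmic Sobolev inequality.

\begin{proof}[Proof of Theorem \ref{second} i)]
Consider products $\chi(t)\psi(x)$ of smooth nonnegative bumps, with $\psi$
unimodal. By mollification, their finite sums approximate any nonnegative
$\varphi$ in $C^1$. By Lemma \ref{energy} we may thus assume that
$\varphi=\chi\psi$. If the claim fails, the event in the statement has
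probability bounded below along a subsequence, and we take it as $A_N$.

We write $o_n$ for nonnegative functions of $t$, not depending on the interval
$I$ below, such that $N^{-1}\sum_n\int_0^To_n\,dt\to0$.

\emph{End sections.} Let $I=[n_1,n_2]\subset[2,N-1]$, and let $\theta^I$ be the
gradient of the logarithm of the relative density of $\xi_I$ under $\nu_t$. Let
$n$ be an end point of $I$ and let $n'=n\pm1\notin I$. Test \eqref{ibp} with
functions of $\xi_I$. For $i\in S_n$ and $j\in S_{n'}$ this gives
\[
\theta_i^I=\nu_t\big[\zeta^{n'}+\theta_i-\bar\theta_{S_{n'}}\,\big|\,\xi_I\big],
\qquad
\nu_t[\zeta_j\,|\,\xi_I]=
\nu_t\big[\zeta^{n'}+\theta_j-\bar\theta_{S_{n'}}\,\big|\,\xi_I\big].
\]
Apply \eqref{poinc} on $S_n\cup S_{n'}$, and use \eqref{tilt}, $M^2/N\to0$ and
\eqref{block2}. We obtain
\begin{equation}\label{ends}
\sum_{i\in S_n}\tilde\E\,|\theta^I_i-D\eta_*(u^n)|^2+
\sum_{j\in S_{n'}}\tilde\E\,\big|\nu_t[\zeta_j|\xi_I]-D\eta_*(u^n)\big|^2
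\le|S|\,o_n .
\end{equation}

\emph{The entropy.} Decompose $H_I$ by the chain rule, one section at a time
from the left. For $n>n_1$, compare the conditional law on $S_n$ with the
product measure obtained by tilting $\lambda$ with
$\exp(D\eta_*(u^{n-1})\cdot\sum_{i\in S_n}\xi_i)$. By Legendre duality and the
logarithmic Sobolev inequality for this measure, the $n$-th term is at most
\[
|S|\,\tilde\E\,\eta_*(u^n)+C\sum_{i\in S_n}\tilde\E\,
\big|\theta_i^{[n_1,n]}-D\eta_*(u^{n-1})\big|^2
\le|S|\big(\tilde\E\,\eta_*(u^n)+o_n\big).
\]
Here we used \eqref{ends} and \eqref{block2}. For the first section we compare
with $\lambda$ itself, and get
$C|S|(1+\tilde\E|u^{n_1}|^2+o_{n_1})$, which is of the form
$|\Lambda|\,o_{n_1}$. Together with \eqref{lower} for $\epsilon=1/|S|$, this
yields
\begin{equation}\label{dens}
\Big|\frac{H_I}{|\Lambda|}-\frac1N\sum_{n\in I}\tilde\E\,\eta_*(u^n)\Big|
\le o_{n_1}+\frac1N\sum_no_n .
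\end{equation}

\emph{The flux.} The process $\xi_I$ has a positive definite diffusion matrix,
because of the bonds $ij$ which leave $I$. So \eqref{follmer} applies to it. The
part of $\mathcal A\zeta$ which depends only on $\xi_I$ is divergence free and
orthogonal to $\zeta$, and does not contribute. On the inner bonds the drift $g$
is absorbed by the dissipation. Denoting by $\sum_\partial$ the sum over the
outgoing bonds, we are left with
\begin{align*}
\frac{dH_I}{dt}\le{}&N\,\tilde\E\Big[\sum_{i\in S_{n_2}}V'(r_{i+e})\,\theta_i^{I,p}
-\sum_{i\in S_{n_1}}p_{i-e}\,\theta_i^{I,r}
+\sigma\sum_\partial\theta_i^I\cdot(\zeta_j-\theta_i^I)\Big]\\
&+C\sqrt N\,\tilde\E\Big[\|g\|^2+\sum_\partial|\theta^I_i|^2\Big].
\end{align*}
Condition on $\xi_I$, and use \eqref{ends}, the Cauchy--Schwarz inequality and
Lemma \ref{energy}. This gives
\begin{equation}\label{flux}
\frac d{dt}\frac{H_I}{|\Lambda|}\le
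\tilde\E\big[q_*(u^{n_1})-q_*(u^{n_2})\big]+o_{n_1}+o_{n_2}.
\end{equation}

Finally, take $I=\{n:\psi(n/N)>y\}$ and integrate \eqref{flux} against
$\chi(t)\,dt\,dy$, over $y>0$. Each $n$ is an end point for a set of $y$ of
measure $O(1/N)$, so the errors vanish in the limit. Integrating by parts in
time and using \eqref{dens}, we find
\[
\liminf_{N\to\infty}\tilde\E\int_{Q_T}\big(\eta_*(u_N)\,\partial_t\varphi
+q_*(u_N)\,\partial_x\varphi\big)\ge0 .
\]
This contradicts the choice of $A_N$.
\end{proof}

The last proof uses the observation of Chen and Frid \cite{CF} that compactness
under rescaling forces periodic solutions to decay.

\begin{proof}[Proof of Theorem \ref{ring}]
On the ring there is no work, and the entropy does not increase. So \eqref{H0}
and Lemma \ref{energy} hold uniformly in time. The proof of Theorem
\ref{apriori} applies with the same boxes and without $\Psi$, and now $K$ and
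$C$ do not depend on $T$.

By \eqref{width} we can choose integers $L=L_N\to\infty$ with $L/T_N\to0$ and
$LN\le M^{2d}$. Cut $[0,T_N]$ into intervals of length $L$ and a negligible
remainder, and restart the process at the interval which contributes most. It
is then enough to treat $T_N=L$.

Extend $\xi$ and $m$ periodically to a rod of length $LN$, and speed up time by
the factor $L$. The resulting profile is $\tilde u_N(t,x)=u_N(Lt,Lx)$ on $Q_1$.
The normalised quantities in Theorem \ref{apriori} are unchanged by this
operation, so they are bounded. The proof of Corollary \ref{block}, with the
time integrals divided by $L$, gives \eqref{block1} for the extension. The
tightness proof of Section \ref{sub:conv} uses only these bounds, the energy
estimate, equation \eqref{meq} and the centring of the jumps. Hence the laws of
$\tilde u_N$ are tight in $L^1(Q_1)^2$.

The function $\tilde u_N$ has period $1/L$ in $x$ and spatial mean
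$\bar\xi_\Lambda$. Therefore
\[
\|\tilde u_N-\bar\xi_\Lambda\|_{L^1(Q_1)}\le
\sup_{|y|\le1/L}\|\tilde u_N(\cdot,\cdot+y)-\tilde u_N\|_{L^1(Q_1)} .
\]
Translations are equicontinuous on compact subsets of $L^1$, so the right hand
side tends to zero in probability. The energy estimate gives uniform
integrability.
\end{proof}

\appendix
\section{Properties of the Tension}\label{app}

Fix $s\in\R$ and put $U(r)=V(r)-sr$. Let $\lambda_s$ be the probability measure
proportional to $e^{-U}dr$, with mean $\rho=G'(s)=\tau^{-1}(s)$. If $r_s$ is the
minimiser of $U$, then
\[
\tfrac{c_1}2(r-r_s)^2\le U(r)-U(r_s)\le\tfrac{c_2}2(r-r_s)^2 .
\]
Consequently $|\rho-r_s|\le C$, and the density of $\lambda_s$ is at most
$Ce^{-c(r-\rho)^2}$, uniformly in $s$.

\begin{prop}\label{tension}
Under \eqref{V} we have $c_1\le\tau'\le c_2$ and $\tau''>0$. Moreover $\tau''$
and $\tau'''$ are bounded and integrable.
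\end{prop}

\begin{proof}
Integration by parts gives
$\lambda_s[(r-\rho)(V'(r)-V'(\rho))]=1$. As in \cite[Appendix A]{MO1}, it
follows that $c_2^{-1}\le G''\le c_1^{-1}$. Furthermore
\[
\tau'=\frac1{G''},\qquad\tau''=-\frac{G'''}{(G'')^3},\qquad
\tau'''=\frac{3(G''')^2}{(G'')^5}-\frac{G^{(4)}}{(G'')^4}.
\]

The polynomial $P=(r-\rho)^2-(G'''/G'')(r-\rho)-G''$ is orthogonal to affine
functions in $L^2(\lambda_s)$ and has two real roots. Let $l$ be the affine
function equal to $V'$ at these roots. Since $V'$ is convex and not affine,
$(V'-l)P$ is nonnegative and not identically zero. Hence
\[
0<\lambda_s[(V'-l)P]=\lambda_s[(V'-s)P]=\lambda_s[P']=-G'''/G'',
\]
which proves $\tau''>0$.

For $n=2,3$ we can write $\partial_s^n\lambda_s=P_n\lambda_s$, where $P_n$ is a
polynomial in $r-\rho$ of degree $n$ with bounded coefficients. Differentiating
the identities $\lambda_s[1]=1$, $\lambda_s[V']=s$ and $\lambda_s[r]=G'$ gives
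\[
V''(\rho)\,G^{(n+1)}(s)=
-\lambda_s\big[\big(V'(r)-V'(\rho)-V''(\rho)(r-\rho)\big)P_n\big].
\]
Since $V''$ is monotone,
\[
|G^{(n+1)}(s)|\le C\int(1+|y|)^{n+1}\,|V''(\rho+y)-V''(\rho)|\,e^{-cy^2}dy .
\]
This is bounded. It is integrable in $\rho$ because
$\int|V''(\rho+y)-V''(\rho)|\,d\rho\le c_2|y|$.
\end{proof}

\begin{lem}\label{stein}
The equation $U'\kappa-\kappa'=r-\rho$ has a solution with
$|\kappa|+|\kappa'|\le C$, uniformly in $s$.
\end{lem}

\begin{proof}
A solution is
\[
\kappa(r)=\int_0^\infty(r-\rho+y)\,e^{U(r)-U(r+y)}dy .
\]
For $|r-r_s|\le1$ it is bounded, and then so is $\kappa'$, by the equation. For
$r\ge r_s+1$ put $a=U'(r)$. Then $a\ge c_1$, $|r-\rho|\le Ca$, and
\[
e^{-ay}(1-c_2y^2/2)\le e^{U(r)-U(r+y)}\le e^{-ay}.
\]
Therefore
\[
|\kappa'|=|a\kappa-(r-\rho)|\le c_2|r-\rho|\,a^{-2}+a^{-1}\le C,
\]
and this also bounds $\kappa$. The case $r\le r_s-1$ is symmetric, because the
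integral over all $y\in\R$ vanishes.
\end{proof}

\end{document}
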